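\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thmbis}{Theorem}
\newtheorem{corbis}[thmbis]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\caly}{\mathcal{Y}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\m}{^{-1}}
\newcommand{\tP}{\tilde P}
\renewcommand{\phi}{\varphi}

\title{Recognizing a hyperbolic group in elementary time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The isomorphism problem for hyperbolic groups is solvable, but the known algorithms stop for reasons of compactness and come with no bound on their running time. We prove that two isomorphic hyperbolic groups, possibly with torsion, are related by an isomorphism that is short in both directions: the bound is a tower of exponentials of fixed height in the sizes of the presentations and the hyperbolicity constants. Our main application is a solution to the isomorphism problem for all hyperbolic groups in elementary time, given linear isoperimetric constants. The proof uses neither Makanin's algorithm, nor $\mathbb{R}$-trees, nor JSJ decompositions.
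\end{abstract}

\section{Introduction}

\subsection{A bound on isomorphisms}

\paragraph{The general problem.}
Suppose that two finite presentations define isomorphic groups. How complicated does an isomorphism between them have to be? When the word problem is solvable, a computable answer amounts to a solution of Dehn's isomorphism problem, and an explicit answer bounds its complexity.

For hyperbolic groups a computable answer exists. The isomorphism problem was solved by Sela for rigid torsion-free hyperbolic groups \cite{Sela}, by Dahmani and Groves for all torsion-free ones \cite{DGr}, and by Dahmani and Guirardel in general \cite{DG11}. These algorithms run several searches in parallel. One shows that they stop by contradiction: otherwise a sequence of morphisms would converge to an action on an $\mathbb{R}$-tree, and Rips theory would produce a splitting that has been excluded. This gives no estimate. To our knowledge no upper bound, not even a primitive recursive one, has been established, even for torsion-free groups.

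\paragraph{Dehn fillings.}
The hyperbolic case is also the base on which later results rest. Dahmani and Guirardel showed that a rigid relatively hyperbolic group with residually finite parabolic subgroups is determined by its finite Dehn fillings \cite{DG18}. They deduced a solution to the isomorphism problem for such groups, and Dahmani and Touikan extended the method to groups that split \cite{DT}. The fillings are hyperbolic groups with much torsion, and both papers compare them by calling the algorithm of \cite{DG11}. We give an independent and quantitative replacement for this algorithm.

\paragraph{Recognizing a hyperbolic group by short maps.}
A presentation has \emph{size at most $n$} if its number of generators plus the total length of its relators is at most $n$. A hyperbolic group has \emph{size at most $n$} if it is given by such a presentation and its Cayley graph is $n$-hyperbolic. The \emph{length} $|\phi|$ of a morphism is the largest word length of the image of a generator. We call a function \emph{elementary} if it is bounded by a tower of exponentials of fixed height.

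\begin{thmbis}[see Theorem \ref{thm_iso}]\label{intro_iso}
There is an elementary function $\Phi$ with the following property. If two hyperbolic groups $G,G'$ of size at most $n$ are isomorphic, then there is an isomorphism $\phi:G\to G'$ with $|\phi|\leq\Phi(n)$ and $|\phi\m|\leq\Phi(n)$.
\end{thmbis}

There is no assumption on torsion, on the number of ends, or on splittings. The main step is a quantitative form of the shortening argument of Rips and Sela \cite{RS94}, in which the source need not be hyperbolic.

\begin{thmbis}[see Theorem \ref{thm_mono}]\label{intro_mono}
There is an elementary function $\Phi$ with the following property. Let $H$ be a one-ended group with a presentation of size at most $n$, and $\Gamma$ a hyperbolic group of size at most $n$. Every monomorphism $H\to\Gamma$ has length at most $\Phi(n)$ after precomposition by an automorphism of $H$ and conjugation in $\Gamma$.
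\end{thmbis}

Delzant bounded the number of conjugacy classes of subgroups of $\Gamma$ isomorphic to $H$ \cite{Delzant}. His method provides short generators for the \emph{image} of a monomorphism. For an isomorphism this says nothing, and the point of Theorem \ref{intro_mono} is that the \emph{given} generators of $H$ have short images.

\subsection{The complexity of the isomorphism problem}

An \emph{isoperimetric constant} for a presentation is a number $K$ such that every word $w$ representing the identity has area at most $K|w|$. For a Dehn presentation one can take $K=1$.

\begin{thmbis}[see Theorem \ref{thm_algo}]\label{intro_algo}
There is an algorithm running in elementary time that solves the following problem. The input is a pair of finite presentations, each with an isoperimetric constant. The output is the answer to the question whether they define isomorphic groups, together with an isomorphism when there is one.
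\end{thmbis}

\begin{corbis}[see Section \ref{sec_appl}]\label{intro_cor}
The isomorphism problem is solvable in elementary time for $C'(1/6)$ presentations, and for one-relator presentations with torsion. So is the homeomorphism problem for closed aspherical triangulated manifolds of dimension at least $5$ with hyperbolic fundamental group, given with an isoperimetric constant.
\end{corbis}

Complexity bounds were known for some neighbouring problems: the isomorphism problem for virtually free groups \cite{SW}, the homeomorphism problem for $3$-manifolds \cite{Kuperberg}, and equations in a hyperbolic group \cite{CE}. The last of these does not bound the algorithms above, since it does not say how many systems of equations they have to solve.

\paragraph{What is not proved.}
We do not enlarge the class of groups in which the isomorphism problem is known to be solvable, and we do not bound the number of Dehn fillings that the algorithm of \cite{DG18} inspects. We make no attempt to minimize the height of the tower. If only presentations are given, isoperimetric constants must first be found by Papasoglu's algorithm \cite{Papasoglu}. That step has no computable time bound, because hyperbolicity is undecidable.

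\paragraph{How to bound an isomorphism.}
Let $\phi:H\to\Gamma$ be a monomorphism. Using the canonical representatives of Rips and Sela, we draw $\phi$ on a presentation complex of $H$ so that long paths match exactly across all but boundedly many small cells. At each scale $r$ we cut these paths into pieces of length at most $2r$ and identify the pieces that match. This yields a new presentation of $H$. At the largest scale it is the given one, and at the smallest scale its generators have short images.

The key fact is that all these presentations have bounded size, and that consecutive ones differ by a bounded substitution. There are only boundedly many presentations of bounded size. If the same one occurs at two scales, an automorphism of $H$ lets us skip all the scales in between. The size bound can fail only because of high powers, which we remove beforehand by Dehn twists.

Several ideas come from elsewhere. Collapsing leaves in a presentation complex is due to Dunwoody \cite{Dunwoody} and Delzant \cite{Delzant}. That a minimal solution of a word equation is determined by what happens near boundedly many points, and has a small description at every scale, goes back to Plandowski and Rytter \cite{PR}, Plandowski \cite{Plandowski} and Je\.z \cite{Jez}. Bounding exponents by linear algebra is Bulitko's lemma, see \cite{KP}. The operations used for word equations preserve the property of being a solution, whereas we must preserve the property of being an isomorphism. This is why our descriptions are presentations of one fixed group, and why exponents are lowered by automorphisms. Finally, we pass from one-ended groups to all groups by slide moves, as in \cite{DG11}.

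\tableofcontents

\section{Bounded quantities}\label{sec_bounded}

In each statement, $n\geq 2$ is an upper bound for the data. A quantity is \emph{bounded} if it is at most $\Phi(n)$, for an elementary function $\Phi$ that depends only on the statement. Given another parameter $L$, it is \emph{$L$-bounded} if it is at most $\Phi(n+L)$. Sums, products and exponentials of bounded quantities are bounded. We often apply a statement with $n$ replaced by a bounded quantity. Such applications are nested only a fixed number of times.

Two generating sets of a group are \emph{$k$-close} if each element of either one has length at most $k$ in the other. They are \emph{close} if this holds for a bounded $k$. We write $\ad_g(x)=gxg\m$.

\subsection{Hyperbolic groups}

\begin{lem}\label{lem_hyp}
Let $\Gamma$ be a group with at most $n$ generators whose Cayley graph is $n$-hyperbolic.
\begin{enumerate}
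\item $\Gamma$ is presented by its relations of bounded length. In particular it has bounded size.
\item Every finite subgroup is conjugate into a ball of bounded radius, hence has bounded order.
\item If two tuples of at most $n$ elements of length at most $n$ are simultaneously conjugate, then they are conjugate by an element of bounded length.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) and (2) see \cite[III.$\Gamma$.2.6, III.$\Gamma$.3.2]{BH}. For (3), let $g$ be a shortest element with $g\m a_ig=b_i$ for all $i$, and let $g_t$ be the prefixes of a geodesic word for $g$. Quadrilaterals are thin, so all the elements $g_t\m a_ig_t$ have bounded length. By minimality the tuples $(g_t\m a_ig_t)_i$ are pairwise distinct. Thus $|g|$ is bounded.
\end{proof}

We also use that hyperbolicity passes through a quasi-isometry with bounded constants, and follows from a linear isoperimetric inequality, with a bounded hyperbolicity constant in both cases. The proofs in \cite[III.H.1.9, III.H.2.9]{BH} are explicit.

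\subsection{Complexes and generating sets}

Group actions on graphs may invert edges. A \emph{$G$-complex of size at most $n$} is a simply connected combinatorial $2$-complex $X$ with an action of $G$ that has at most $n$ orbits of cells, vertex stabilizers of order at most $n$, and $2$-cells of perimeter at most $n$. Distances are measured in the $1$-skeleton, which has bounded valence. Given a base vertex $o$, put
$$S(X)=\{g\in G \mid d(o,go)\leq 2n+1\}.$$

\begin{lem}\label{lem_svarc}
The set $S(X)$ has bounded cardinality and generates $G$. The orbit map is a quasi-isometry with bounded constants, and $G$ is presented on $S(X)$ by its relations of bounded length.
\end{lem}

This is the usual argument of \cite[I.8.10, I.8.19]{BH}. One assigns to each vertex $x$ an element $g$ with $d(go,x)\leq n$. This turns edge paths into words, and $2$-cells into relations of bounded length.

The next lemma is the source of all our bounds. Its first conclusion does not depend on $m$.

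\begin{lem}[Removing repetitions]\label{lem_repeat}
Let $S_0,\dots,S_m$ be generating sets of $G$, each of cardinality at most $n$, such that $G$ is presented on each $S_i$ by its relations of length at most $n$. Assume that $S_i$ and $S_{i+1}$ are $n$-close for all $i$. Consider at most $n$ tuples $U_j$ of at most $n$ elements of $G$, and assume that for all $i,j$ some conjugate of $U_j$ has entries of $S_i$-length at most $n$.

Then there is $\beta\in\Aut(G)$, sending each $U_j$ to a conjugate, such that $\beta(S_0)$ is close to $S_m$. Moreover $\beta$ and $\beta\m$ have $m$-bounded length with respect to $S_0$.
\end{lem}

\begin{proof}
Order each $S_i$. Its \emph{type} consists of its relations of length at most $n$, together with words of length at most $n$ representing a conjugate of each $U_j$. The number of possible types is bounded. If $S_i$ and $S_k$ have the same type and $i<k$, there is an automorphism $\beta_1$ sending $S_i$ to $S_k$ and each $U_j$ to a conjugate. Then
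$$\beta_1(S_0),\dots,\beta_1(S_i)=S_k,\ S_{k+1},\dots,S_m$$
is a shorter sequence satisfying the same hypotheses. Repeating, we obtain a sequence of bounded length from some $\beta(S_0)$ to $S_m$. The last assertion holds because $S_m$ is $n^m$-close to $S_0$.
\end{proof}

\subsection{Linear algebra}

\begin{lem}\label{lem_linear}
Let $A$ be an integer matrix with at most $n$ rows and columns and with entries of absolute value at most $n$. Let $m$ be a vector with entries in $\bbN$ such that $\|Am\|_\infty\leq n$.
\begin{enumerate}
\item The rational kernel of $A$ has a basis of bounded integer vectors, and $m$ is the sum of a bounded rational vector and a vector of this kernel.
\item If $\|m\|_\infty$ exceeds a suitable bounded constant, there is a non-zero integer vector $\nu$ with $A\nu=0$ and $0\leq\nu\leq m$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is Cramer's rule. For the second, the polyhedron $\{x\geq0\mid Ax=Am\}$ has bounded vertices, and its recession cone is spanned by bounded integer vectors. By Carath\'eodory's theorem, $m$ is the sum of a bounded non-negative vector and of at most $n$ terms $c_i\nu_i$, where $c_i\geq0$ and $\nu_i$ is one of these spanning vectors. If $m$ is large then some $c_i$ is at least $1$, and $\nu=\nu_i$ works.
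\end{proof}

\section{Tight maps}\label{sec_tight}

\subsection{Systems}

\begin{dfn}
A \emph{system} is a finite connected $2$-complex $P$ with a subcomplex $P_0$, such that every $2$-cell outside $P_0$ is a triangle with a distinguished \emph{long side} $e$ and two short sides $e',e''$, its boundary being $e'e''e\m$. Its \emph{size} is its number of cells plus the total perimeter of its $2$-cells.

Let $G=\pi_1P$, let $\tP$ be the universal cover, and let $\tP_0$ be the preimage of $P_0$. Let $\calk$ be a graph on which $G$ acts with finite vertex stabilizers. A \emph{tight map} is an equivariant map $f:\tP^{(1)}\to\calk$ such that:
\begin{itemize}
\item each edge is sent to a reduced edge path, possibly constant;
\item each edge of $\tP_0$ is sent to a path of length at most $1$;
\item for each triangle outside $\tP_0$, the path $f(e)$ is the concatenation of $f(e')$ and $f(e'')$, without cancellation.
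\end{itemize}
Its \emph{length} $|f|$ is the sum of the lengths of the images of the edges of $P$.
\end{dfn}

In a system, the word \emph{triangle} will always mean a $2$-cell outside $P_0$. The graph $\calk$ need not be locally finite. Tight maps arise as follows.

\begin{lem}\label{lem_make_tight}
Let $P'$ be a connected simplicial $2$-complex with at most $n$ cells, $P'_0$ a subgraph, and $G=\pi_1P'$. Let $\calk$ be as above, and let $f'$ be an equivariant map from the $1$-skeleton of $\tP'$ to $\calk$ that sends edges to edge paths of length at most $L$. Assume that the edges over $P'_0$ have images of length at most $n$, and that the boundary of each $2$-simplex is sent to a loop whose cyclic reduction has length at most $n$.

Then $P'$ has a subdivision that is a system $(P,P_0)$ of bounded size, with $P'_0\subset P_0$, carrying a tight map $f$ of $L$-bounded length. The boundaries of the $2$-cells of $\tP_0$ are sent by $f$ to the non-trivial cyclic reductions above.
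\end{lem}

\begin{proof}
Reduce the images of the edges, and subdivide the edges of $P'_0$ into pieces whose images have length at most $1$. We work in one lift of each $2$-simplex and extend equivariantly. Its boundary loop reduces to $ucu\m$ with $|c|\leq n$. If $c$ is non-trivial, draw in the simplex an edge mapped to $u$, ending on a small $2$-cell whose boundary has $|c|$ edges and is mapped to $c$. Put this cell in $P_0$.

What remains of the simplex is a polygon with boundedly many sides, whose boundary lifts to a closed path in the universal cover of $\calk$. Triangulate it by diagonals, sent to reduced paths. Each resulting face is sent to a tripod. Add a vertex in the face, send it to the centre of the tripod, and join it to the three corners. The three new faces are triangles of the required form.
\end{proof}

\subsection{Statement of the shortening theorem}

The following result is proved in Sections \ref{sec_short} and \ref{sec_scales}. It involves no hyperbolicity.

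\begin{thm}\label{thm_tech}
Let $(P,P_0)$ be a system of size at most $n$. Assume that the finite subgroups of $G=\pi_1P$ have order at most $n$, and let $S=S(\tP)$. Let $f:\tP^{(1)}\to\calk$ be a tight map of length $L$.

Then there are an automorphism $\alpha$ of $G$, a $G$-complex $X$ of bounded size, and an equivariant map $h:X^{(1)}\to\calk$, such that:
\begin{enumerate}
\item $\alpha(S)$ is close to $S(X)$;
\item $\alpha$ agrees with an inner automorphism on the image of the fundamental group of each component of $P_0$;
\item $\alpha$ and $\alpha\m$ have $L$-bounded length;
\item $h$ sends each edge that lies in a $2$-cell to an edge, and sends the boundary of each $2$-cell onto the $f$-image of the boundary of a $2$-cell of $\tP_0$.
\end{enumerate}
\end{thm}

We keep the hypotheses of this theorem until the end of Section \ref{sec_scales}. In particular, vertex stabilizers in $\calk$ have order at most $n$.

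\subsection{Positions, rungs and leaves}

If an edge of $P$ or $\tP$ has an image of length $k$, we parametrize it by $[0,k]$ and call its integer points \emph{positions}. Distances along an edge refer to this parametrization. An edge with $k=0$ is \emph{null}.

In a triangle, the position of the long side $e$ at which $f(e')$ ends is the \emph{seam}. Each position of $e$ corresponds to a position of $e'$ or $e''$, and we join the two by an arc across the triangle, called a \emph{rung}. The \emph{depth} of the rung is its distance to the seam, and the rung is \emph{$r$-deep} if its depth is greater than $r$. An $r$-deep rung identifies the $r$-neighbourhoods of its two ends in their edges. If one of these neighbourhoods reaches an end of its edge, the other does so at the same place.

A \emph{leaf} is a class for the equivalence relation on the positions of $\tP$ generated by rungs, by null edges, and by the identification of ends of edges at a common vertex. The map $f$ is constant on leaves. A leaf is \emph{regular} if it contains no end of an edge. A \emph{corner} is a position that is a seam or an end of its edge. There are at most $2n$ corners in $P$.

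\begin{lem}\label{lem_near}
Assume that no leaf is regular, and let $s\geq0$. Then every position is joined by a chain of $s$-deep rungs to a position at distance at most $s$ from a corner.
\end{lem}

\begin{proof}
Follow rungs from the given position towards an end of an edge, and stop at the first position within distance $s$ of a corner. The depth of a rung is the distance from either of its ends to some corner, so all the rungs used are $s$-deep.
\end{proof}

\section{Shortening tight maps}\label{sec_short}

We describe two operations that decrease the length of a tight map.

\subsection{Erasing regular leaves}

\begin{lem}\label{lem_erase}
If $f$ has a regular leaf, then $f=h_1\circ f_1$, where $f_1:\tP^{(1)}\to\calk_1$ is a tight map with $|f_1|<|f|$, and $h_1:\calk_1\to\calk$ is an equivariant map sending edges to non-constant edge paths.
\end{lem}

\begin{proof}
Let $C$ be the set of positions lying in non-regular leaves. It contains the corners and is invariant under rungs. It cuts the non-null edges into arcs, and in each triangle the arcs of the long side correspond to the arcs of the short sides. Let $\calk_1$ be the graph whose vertices are the non-regular leaves, and whose edges are the arcs modulo this correspondence. No arc is identified with its own reverse, because a non-constant reduced path differs from its reverse.

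The map $f$ factors through the natural map $f_1$ to $\calk_1$. Thus vertex stabilizers in $\calk_1$ are finite and $f_1$ sends edges to reduced paths. So $f_1$ is tight, and it is shorter than $f$ since some position is not in $C$.
\end{proof}

\subsection{Removing high powers by Dehn twists}

Given $\tau\in\Aut(G)$, a map $f'$ is \emph{$\tau$-equivariant} if $f'(gx)=\tau(g)f'(x)$. Such a map becomes equivariant if we let $g$ act on $\tP$ as $\tau\m(g)$. This change of action replaces $S(\tP)$ by its image under $\tau$.

\begin{prop}\label{prop_twist}
There is a bounded constant $E$ with the following property. Assume that $f$ has no regular leaf. Assume that two positions $x,x'$ at distance $\ell\geq1$ on an edge of $P$ are joined by a chain of $r$-deep rungs that preserves the orientation of this edge, and that $r\geq E\ell$.

Then there are $\tau\in\Aut(G)$ and a $\tau$-equivariant tight map $f':\tP^{(1)}\to\calk$ with $|f'|<|f|$. On each component of $\tP_0$, the map $f'$ agrees with $f$ followed by an element of $G$. The automorphism $\tau$ satisfies conclusions (2) and (3) of Theorem \ref{thm_tech}.
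\end{prop}

\begin{proof}
We may assume that $\calk$ is connected. Let $T$ be its universal cover, and let $V$ be the group of lifts to $T$ of the elements of $G$. We write $v\mapsto\bar v$ for the projection $V\to G$. Vertex stabilizers in $V$ have order at most $n$.

Let $\hat P$ be the universal cover of $P$ with the open $2$-cells of $P_0$ removed, and let $\hat G$ be its deck group. Then $f$ lifts to a map $\hat f:\hat P^{(1)}\to T$, equivariant for a morphism $\rho:\hat G\to V$ that lifts the projection $\hat G\to G$. It sends edges to geodesics.

\medskip\noindent\emph{Step 1: the axis.}
The $r$-neighbourhoods of $x$ and $x'$ do not reach the ends of the edge. Otherwise $x$ and $x'$ would be at the same distance from the same end. Lift the edge to $\hat P$, and lift the chain to one going from $x'$ to $\gamma_0x$, with $\gamma_0\in\hat G$. The element $z_0=\rho(\gamma_0)$ shifts the segment $\hat f([x-r,x+r])$ along itself by $\ell$. So $z_0$ is hyperbolic, with translation length $\ell$ and with an axis $\Lambda$ containing this segment. Put $z=z_0^{n!}$ and $t=n!\,\ell$. We take $E>n!$, so that $r>t$.

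Suppose that $v\in V$ and that $v\Lambda\cap\Lambda$ has length at least $t$. Choose $z_1=vz_0^{\pm1}v\m$ translating in the same direction as $z_0$ on this intersection. The elements $z_1^{-i}z_0^i$, for $0\leq i\leq n$, fix a common vertex, so two of them coincide. Hence $z_1^{n!}=z$, and $v\Lambda=\Lambda$.

Thus distinct $V$-translates of $\Lambda$ overlap in length less than $t$. Moreover, each oriented translate carries a well defined conjugate of $z^{\pm1}$, which translates it forward by $t$.

\medskip\noindent\emph{Step 2: runs.}
Let $a$ be an edge of $\hat P$ whose image meets a translate of $\Lambda$ in a segment $I$ of length greater than $2t$. Removing a segment of length $t$ at each end of $I$ leaves a subsegment $b$ of $a$, which we call a \emph{run}. The runs of an edge are disjoint, and edges over $P_0$ have none. An oriented run $b$ determines a conjugate $z_b$ of $z^{\pm1}$ as in Step 1.

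In a triangle, each run of a short side is contained in a run $b$ of the long side, on the same translate of $\Lambda$. We call it a \emph{piece} of $b$. If the seam is not interior to the segment $I$ defining $b$, then $b$ coincides with its only piece. Otherwise we call $b$ \emph{singular}. In that case $I$ extends by more than $t$ on one side of the seam, so a triangle has at most two singular runs. A singular run has at most two pieces.

Define a graph $\caly$ with an action of $\hat G$ as follows. Take one edge for each run, and identify each non-singular run of a triangle with its piece. For each singular run $b$, add at most three edges, called \emph{links}, so that the links and the pieces of $b$ form a path from the initial to the terminal end of $b$. Each component of $\caly$ maps to a translate of $\Lambda$, and links map to segments of length at most $2t$.

Every run is identified with a singular run or with a piece of one. Otherwise the leaf through one of its positions would stay among the runs identified with it, and would be regular. Hence $\caly$ has at most $12n$ orbits of edges.

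Let $\caly_0$ be the component of the run containing $x$ and $x'$. Let $H<\hat G$ be the group of elements that preserve $\caly_0$ and the orientation of $\Lambda$. The quotient graph $Y=\caly_0/H$ has at most $24n$ edges. Since $r>t$, all positions in the chain from $x'$ to $\gamma_0x$ lie in runs of $\caly_0$. Therefore $\gamma_0\in H$.

\medskip\noindent\emph{Step 3: deformations.}
A \emph{weight} is a $\hat G$-invariant integer function $\mu$ on the unoriented runs, vanishing outside $\hat G\caly_0$, such that in each triangle the weight of a run of the long side is the sum of the weights of its pieces. Weights are the integer solutions of a linear system with a bounded number of unknowns and equations, and bounded coefficients.

Let $\mu$ be a weight. For an oriented edge $a$ with successive runs $b_1,\dots,b_k$, put
$$w(a)=z_{b_1}^{\mu(b_1)}\cdots z_{b_k}^{\mu(b_k)}.$$
Then $w(a\m)=w(a)\m$, and $w(e)=w(e')w(e'')$ in each triangle. Since $\hat P$ is simply connected, there is a function $g_\mu$ from its vertices to $V$ that is trivial at the base vertex $o$ and is multiplied on the right by $w(a)$ along each edge $a$. Extend $g_\mu$ to the ends of runs by taking the partial products in $w(a)$. Since pieces are subsegments of runs, $g_\mu$ is well defined on the vertices of $\caly$ and is constant along links.

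The formula $\rho_\mu(\gamma)=g_\mu(\gamma o)\rho(\gamma)$ defines a morphism $\hat G\to V$, and
\begin{equation}\label{eq_equiv}
g_\mu(\gamma y)=\rho_\mu(\gamma)\,g_\mu(y)\,\rho(\gamma)\m
\end{equation}
for every $\gamma\in\hat G$ and every vertex or end of a run $y$. The function $g_\mu$ is constant on each connected subgraph over $P_0$. By \eqref{eq_equiv}, $\rho_\mu$ is conjugate to $\rho$ on the stabilizer of such a subgraph. In particular $\rho_\mu$ induces an endomorphism $\tau_\mu$ of $G$, which satisfies conclusion (2) of Theorem \ref{thm_tech}.

For a path $c$ in $\caly_0$ or $Y$, let $\mu(c)$ be the sum of the weights of its runs, with signs given by the orientation of $\Lambda$. Let $\lambda(c)$ be its signed length along $\Lambda$, divided by $t$. Along a path $c$ of $\caly_0$, the function $g_\mu$ is multiplied by $z^{\mu(c)}$. So for $\gamma\in H$ we may define $\mu(\gamma)=\mu(c)$ and $\lambda(\gamma)=\lambda(c)$, where $c$ is any path from a vertex $y$ to $\gamma y$. These are morphisms on $H$, and their values are those of $\mu$ and $\lambda$ on the loops of $Y$. By \eqref{eq_equiv},
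\begin{equation}\label{eq_period}
\rho_\mu(\gamma)=g_\mu(y)\,z^{\mu(\gamma)}\rho(\gamma)\,g_\mu(y)\m\qquad(\gamma\in H).
\end{equation}

\medskip\noindent\emph{Step 4: choice of a weight.}
For a run $b$ in $\hat G\caly_0$, put $m(b)=\lfloor |b|/t\rfloor$. The vector $m$ satisfies the equations for weights up to errors of at most $4$. For every simple loop $c$ of $Y$, the difference $m(c)-\lambda(c)$ is bounded.

\emph{We claim that if $\bar z$ has infinite order in $G$, then $m(c)$ is bounded for all simple loops $c$ of $Y$.} Let $\mu$ be any weight, and let $\gamma\in H$ satisfy $\lambda(\gamma)=0$. Then $\rho(\gamma)$ fixes $\Lambda$ pointwise, so the image of $\gamma$ in $G$ has finite order, and so does its image under $\tau_\mu$. Since $z$ commutes with $\rho(\gamma)$, equation \eqref{eq_period} forces $\mu(\gamma)=0$. As $\lambda(H)$ is cyclic, it follows that $\mu=\kappa_\mu\lambda$ on $H$ for some constant $\kappa_\mu$. Evaluating at $\gamma_0$ shows that $\kappa_\mu=\pm n!\,\mu(\gamma_0)$ is an integer.

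By Lemma \ref{lem_linear}(1), the rational span of the weights has a basis of bounded weights. If $\kappa_\mu\neq0$ for some $\mu$ in this basis, then $|\lambda(c)|\leq|\mu(c)|$ is bounded. Otherwise all weights vanish on the loops of $Y$. By Lemma \ref{lem_linear}(1) again, $m$ then agrees on these loops with a bounded vector. This proves the claim.

Consider the equations defining weights. If $\bar z$ has infinite order, add the equations $\mu(c)=0$, where $c$ ranges over a basis of $H_1(Y)$ consisting of simple loops. In both cases $m$ solves the system up to bounded errors. The run containing $x$ has $m(b)\geq 2E/n!-3$. So for a suitable bounded $E$, Lemma \ref{lem_linear}(2) gives a non-zero solution $\nu$ with $0\leq\nu\leq m$.

\medskip\noindent\emph{Step 5: the new map.}
Put $\hat f'(y)=g_{-\nu}(y)\hat f(y)$ on vertices, and extend by geodesics. This map is $\rho_{-\nu}$-equivariant. The new image of an edge is obtained from the old one by cutting a segment of length $t\nu(b)$ out of each run $b$, and translating what follows back along the axis. No cancellation occurs, since the path follows that axis on both sides of the cut.

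As $\nu$ is a weight, lengths are still additive in triangles. So $\hat f'$ descends to a tight map $f'$ that is equivariant for $\tau=\tau_{-\nu}$ and is shorter than $f$. On a component of $\tP_0$ it is a translate of $f$.

We check that $\tau$ is an automorphism. If $\bar z$ has finite order, then $\bar z_0$ has order at most $n$. Thus $\bar z=1$ and $\tau$ is the identity. Otherwise $\nu$ vanishes on $H$. Let $\mu,\mu'$ be multiples of $\nu$. Applying \eqref{eq_period} to $\gamma_0^{n!}$, and translating by \eqref{eq_equiv}, we get
$$\tau_\mu(\bar z_b)=\bar g_\mu(y)\,\bar z_b\,\bar g_\mu(y)\m$$
for every run $b$ in $\hat G\caly_0$ and each end $y$ of $b$. By induction on the number of runs crossed by a path from $o$ to $y$, this gives $\tau_\mu(\bar g_{\mu'}(y))\,\bar g_\mu(y)=\bar g_{\mu+\mu'}(y)$. Hence $\tau_\mu\tau_{\mu'}=\tau_{\mu+\mu'}$, and $\tau_\nu$ is the inverse of $\tau$.

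Finally we bound lengths. The chain of rungs may be chosen to visit each oriented position of $P$ at most once. Any run of $\hat G\caly_0$ is joined to a translate of the run of $x$ by a sequence of runs that are distinct modulo $\hat G$, consecutive ones lying on a common triangle. So $\bar z_b$ has $L$-bounded length for each such run $b$ at bounded distance from $o$. Since $\nu\leq L$, both $\tau_{-\nu}$ and $\tau_\nu$ have $L$-bounded length.
\end{proof}

We call a tight map \emph{minimal} if it has no regular leaf and admits no pair of positions as in Proposition \ref{prop_twist}.

\section{Presentations at every scale}\label{sec_scales}

In Sections \ref{sec_cut} and \ref{sec_complexes}, the map $f$ is minimal.

\subsection{Cut points}\label{sec_cut}

Let $r\geq1$. A \emph{grid point} is a position at distance $0$, $r$ or $2r$ from a corner of its edge. There are at most $10n$ grid points in $P$. Let $C_r$ be the set of positions joined to a grid point by a chain of $r$-deep rungs. It contains the corners and is invariant under $r$-deep rungs.

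\begin{lem}\label{lem_cut}
Every position is at distance less than $r$ from a point of $C_r$. A segment of length $r$ in an edge contains a bounded number of points of $C_r$.
\end{lem}

\begin{proof}
By Lemma \ref{lem_near}, a position $x$ is joined by $2r$-deep rungs to a position $y$ within distance $2r$ of a corner. There is a grid point at distance less than $r$ from $y$. The rungs parallel to this chain at distance less than $r$ are $r$-deep. They carry the grid point to a point of $C_r$ at distance less than $r$ from $x$.

For the second assertion, orient the edge. Each of its points in $C_r$ is joined by $r$-deep rungs to one of at most $20n$ oriented grid points of $P$. Two points joined to the same one are joined to each other by a chain preserving the orientation. By minimality they are more than $r/E$ apart. The segment therefore contains at most $20n(E+1)$ points of $C_r$.
\end{proof}

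\subsection{The complexes $X_r$}\label{sec_complexes}

The set $C_r$ cuts the non-null edges of $\tP$ into \emph{arcs}, of length less than $2r$. In each triangle, draw the $r$-deep rungs at the points of $C_r$. They divide the triangle into one \emph{central cell}, which contains the seam, and \emph{strips}. A strip lies between an arc of the long side and the corresponding arc of a short side. By Lemma \ref{lem_cut}, the central cell lies within distance $3r$ of the seam, and its boundary contains a bounded number of arcs.

Define $X_r$ by collapsing to a point each connected union of null edges and of these rungs, and then collapsing each strip to an edge. The $2$-cells of $X_r$ are the central cells and the cells of $\tP_0$.

We also define $X_0$. Here $C_0$ is the set of all positions and all rungs are collapsed. The triangles then consist of strips only, so the only $2$-cells of $X_0$ are those of $\tP_0$.

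For $r\geq0$ let $q_r:\tP^{(1)}\to X_r^{(1)}$ be the quotient map. The base vertex of $X_r$ is $q_r(o)$. The map $f$ factors through $q_r$.

\begin{lem}\label{lem_size}
For every $r\geq0$, $X_r$ is a $G$-complex of bounded size.
\end{lem}

\begin{proof}
The collapses have connected fibres, so $X_r$ is simply connected. Vertex stabilizers have order at most $n$, because $f$ factors through $q_r$. We have seen that $2$-cells have bounded perimeter, and they form at most $n$ orbits.

Let $r\geq1$. By Lemma \ref{lem_near}, an end of an arc is joined by $3r$-deep rungs to a position within distance $3r$ of a corner. These rungs carry the whole arc along, through strips. Hence each edge of $X_r$ is represented by an arc within distance $5r$ of a corner. By Lemma \ref{lem_cut} there are boundedly many orbits of such arcs, and therefore of edges and vertices. For $r=0$ the same argument applies with $1$-deep rungs.
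\end{proof}

\begin{lem}\label{lem_compare}
If $r$ and $r'$ are consecutive terms of the sequence $0,1,2,4,8,\dots$, then $S(X_r)$ and $S(X_{r'})$ are close. If $r\geq\max(|f|,1)$, then $S(X_r)$ is close to $S(\tP)$.
\end{lem}

\begin{proof}
Let $r,r'$ be consecutive, in either order, and put $s=3\max(r,r')$. By Lemma \ref{lem_cut}, $q_{r'}$ sends each arc of $C_r$ to a path of bounded length. We show that it also sends each vertex $v$ of $X_r$, viewed as a subset of $C_r$, to a set of bounded diameter.

An $s$-deep rung lies in a strip of scale $r'$, so its two ends have the same image under $q_{r'}$. The ends of any other rung have images at bounded distance, as one sees by going along the long side to the seam, around the central cell, and back along the short side.

Now $v$ is a union of classes for the relation generated by $s$-deep rungs, and $q_{r'}$ is constant on each class. By Lemma \ref{lem_near}, each class contains a point of $C_r$ within distance $s$ of a corner. Such points form boundedly many $G$-orbits, and the stabilizer of $v$ has order at most $n$. So $v$ is a union of boundedly many classes. These classes are connected to one another by rungs of depth at most $s$, by null edges, and by common vertices. Hence $q_{r'}(v)$ has bounded diameter.

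It follows that the displacement of the base vertex of $X_{r'}$ by $g\in G$ is at most a bounded affine function of the displacement of the base vertex of $X_r$. By symmetry and Lemma \ref{lem_svarc}, the two generating sets are close.

If $r\geq|f|$, no rung is $r$-deep and $C_r$ is the set of corners. Then $X_r$ is obtained from $\tP$ by subdividing at the seams and collapsing the connected unions of null edges. Each such union has a stabilizer of order at most $n$, hence has at most $n^2$ edges. The last assertion follows.
\end{proof}

\subsection{Proof of the shortening theorem}

\begin{proof}[Proof of Theorem \ref{thm_tech}]
Apply Lemma \ref{lem_erase} and Proposition \ref{prop_twist} as long as possible, changing the action on $\tP$ after each twist. After at most $L$ steps we reach a minimal tight map $f_*:\tP^{(1)}\to\calk_*$. We also get an equivariant map $h_*:\calk_*\to\calk$, which is the composite of the maps given by Lemma \ref{lem_erase}. On each component of $\tP_0$, the map $h_*f_*$ is a translate of $f$. The generating set $S(\tP)$ has become $\tau(S)$, where $\tau$ is an automorphism satisfying (2) and (3).

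Construct the complexes $X_r$ for $f_*$, choose an integer $k\leq L$ with $2^k\geq L$, and consider the sequence
$$\tau(S),\ S(X_{2^k}),\ \dots,\ S(X_2),\ S(X_1),\ S(X_0).$$
For each component of $P_0$, let $U_j$ be a tuple generating the image of its fundamental group, represented by loops of bounded length. An edge of $\tP_0$ is sent to a vertex or an edge of $X_r$. So a conjugate of $U_j$ has bounded length in each of these generating sets.

By Lemmas \ref{lem_svarc}, \ref{lem_size} and \ref{lem_compare}, we may apply Lemma \ref{lem_repeat}. It provides an automorphism $\beta$, satisfying (2) and (3), such that $\beta\tau(S)$ is close to $S(X_0)$. Put $\alpha=\beta\tau$ and $X=X_0$, and let $h$ be the map induced by $h_*f_*$. Conclusion (4) holds because the $2$-cells of $X_0$ are those of $\tP_0$.
\end{proof}

\section{Bounds on isomorphisms}

\subsection{Canonical representatives}

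We use the following theorem of Rips and Sela \cite{RS95}. See \cite[Section 9]{DG10} for its use in the presence of torsion.

\begin{thm}[Rips--Sela]\label{thm_RS}
Let $\Gamma$ be a hyperbolic group of size at most $n$. There is a connected graph $\calk$ with a proper cocompact action of $\Gamma$, and an equivariant embedding of $\Gamma$ in its vertex set that is a quasi-isometry with bounded constants, such that the following holds.

Let $P'$ be a connected simplicial $2$-complex with at most $n$ cells, and let $\phi:\pi_1P'\to\Gamma$ be a morphism. Every $\phi$-equivariant map from the vertices of $\tP'$ to $\Gamma$ extends equivariantly to a map from the $1$-skeleton to $\calk$ such that:
\begin{itemize}
\item an edge whose ends have images at distance $d$ is sent to an edge path of length at most $B(d+1)$, with $B$ bounded;
\item the boundary of each $2$-simplex is sent to a loop whose cyclic reduction has bounded length.
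\end{itemize}
\end{thm}

In the language of \cite{RS95}, the path attached to an edge is the sequence of slices of the canonical cylinder between the images of its ends. Slices have bounded diameter, consecutive slices are at bounded distance, and for the three sides of a simplex these sequences agree except for boundedly many slices near the centre. One takes as vertices of $\calk$ the non-empty subsets of $\Gamma$ of suitably bounded diameter, two of them being adjacent when their union has suitably bounded diameter. Torsion-freeness serves in \cite{RS95} only to replace slices by points, which we do not need. The constants of the construction are explicit. They are obtained from the number of simplices by counting subsets and paths in balls of explicit radius, and so they are bounded in our sense.

\subsection{Groups with at most one end}

\begin{thm}\label{thm_mono}
Let $H$ be a finite or one-ended group with a presentation of size at most $n$. Consider at most $n$ finite subgroups of $H$, whose elements have length at most $n$. Let $\phi:H\to\Gamma$ be a monomorphism to a hyperbolic group of size at most $n$.

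Then there are $\alpha\in\Aut(H)$ and $\gamma\in\Gamma$ such that $\ad_\gamma\circ\phi\circ\alpha$ has bounded length. Moreover $\alpha$ agrees with an inner automorphism on each of the given finite subgroups, and $\alpha^{\pm1}$ has $|\phi|$-bounded length.
\end{thm}

\begin{proof}
If $H$ is finite, this is Lemma \ref{lem_hyp}(2). So assume that $H$ is one-ended. Its finite subgroups have bounded order.

For each given subgroup $U$, attach to the presentation complex of $H$ an edge ending at a new vertex. At this vertex attach one loop for each element of $U$, and a $2$-cell expressing this loop as a word in the generators. Let $P'$ be a triangulation of the result, and let $P'_0$ be the union of the new loops.

By Lemma \ref{lem_hyp}, there is $x_U\in\Gamma$ of $|\phi|$-bounded length such that the elements of $x_U\m\phi(U)x_U$ have bounded length. Send the lift of the new vertex at which the loops read $U$ to $x_U$. Send to $x_U$ also the interior vertices of the lifted loops that start there. Send a lift near $o$ of every other vertex to $1$, and extend equivariantly.

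Theorem \ref{thm_RS} and Lemma \ref{lem_make_tight} now give a system of bounded size, with $P'_0\subset P_0$, and a tight map to $\calk$ of $|\phi|$-bounded length. Here $H$ acts on $\calk$ through $\phi$, and stabilizers are finite because $\phi$ is injective. The given generating set $S$ of $H$ is close to $S(\tP)$. Let $\alpha$, $X$ and $h$ be given by Theorem \ref{thm_tech}.

Since $X$ is simply connected, an edge lying in no $2$-cell separates it. Remove all these edges. The remaining components are the vertices of an $H$-tree with finite edge stabilizers. As $H$ is one-ended, it preserves one component $X'$. This component is convex in $X^{(1)}$, and $h$ is $1$-Lipschitz on it.

Since $X$ has bounded size, $X'$ has a vertex $x$ at bounded distance from the base vertex. The elements of $\alpha(S)$ move $x$ by a bounded amount. So the elements of $\phi\alpha(S)$ move $h(x)$ by a bounded amount in $\calk$. Taking $\gamma\m\in\Gamma$ at bounded distance from $h(x)$ finishes the proof.
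\end{proof}

Theorem \ref{thm_mono} does not by itself bound the inverse of a short isomorphism. For this we apply it to iterates, as in the proof of the co-Hopf property in \cite{RS94}.

\begin{prop}\label{prop_inverse}
Let $H,H'$ be finite or one-ended hyperbolic groups of size at most $n$. For every isomorphism $\phi:H\to H'$, the length of $\phi\m$ is $|\phi|$-bounded.
\end{prop}

\begin{proof}
By Theorem \ref{thm_mono} there is an isomorphism $\psi:H'\to H$ of bounded length. Put $\eta=\psi\phi\in\Aut(H)$. For each $i\geq0$, Theorem \ref{thm_mono} gives $\alpha_i$ and $\gamma_i$ such that $\ad_{\gamma_i}\eta^i\alpha_i$ has bounded length. There is only a bounded number of such endomorphisms, so two of them coincide, for bounded indices $i<j$. Then
$$\theta=\eta^{j-i}\alpha_j\alpha_i\m$$
is an inner automorphism.

The maps $\eta^i$ and $\eta^j$ have $|\phi|$-bounded length. Hence so do $\alpha_i^{\pm1}$, $\alpha_j^{\pm1}$ and $\theta$. By Lemma \ref{lem_hyp}(3), applied to the generators and their images, $\theta$ is the conjugation by an element of $|\phi|$-bounded length. So $\theta\m$ has $|\phi|$-bounded length as well. We conclude with the formula
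$$\phi\m=\eta^{\,j-i-1}\,\alpha_j\,\alpha_i\m\,\theta\m\,\psi.\qedhere$$
\end{proof}

\subsection{Splittings over finite groups}

A \emph{Stallings--Dunwoody tree} for $G$ is a cocompact $G$-tree without inversions, whose edge stabilizers are finite and whose vertex stabilizers are finite or one-ended. Every finitely presented group has one \cite{Dunwoody}. All of them have the same elliptic subgroups. A graph of groups is \emph{reduced} if no edge that is not a loop has an attaching map that is onto.

We say that a graph of groups with finite edge groups is \emph{bounded} if it has a bounded number of edges, its vertex groups are hyperbolic of bounded size, and its attaching maps take values in balls of bounded radius. Its fundamental group then has a standard presentation of bounded size, and changing the maximal tree gives a close generating set. An isomorphism is \emph{bounded} if both it and its inverse have bounded length.

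\begin{prop}\label{prop_SD}
Let $G$ be a hyperbolic group of size at most $n$. There is a bounded isomorphism from $G$ to the fundamental group of a bounded reduced graph of groups whose Bass--Serre tree is a Stallings--Dunwoody tree.
\end{prop}

\begin{proof}
Let $T$ be a Stallings--Dunwoody tree, and let $P'$ be a triangulation of the presentation complex of $G$. Choose an equivariant map from the vertices of $\tP'$ to the vertices of $T$. Define a graph $\calk$ whose vertices are the edges of $T$ and the vertices of $\tP'$. An edge of $T$ is \emph{attached} to its two ends, and a vertex of $\tP'$ is attached to its image. Two distinct vertices of $\calk$ are adjacent if they are attached to a common vertex of $T$. This vertex is unique, and we call it the \emph{colour} of the edge joining them. Vertex stabilizers in $\calk$ are finite.

Send an edge $[x,y]$ of $\tP'$ to the path $x,\varepsilon_1,\dots,\varepsilon_k,y$, where the $\varepsilon_i$ are the edges of the geodesic of $T$ between the images of $x$ and $y$. The boundary of a $2$-simplex is sent to a loop that reduces cyclically to three edges of the same colour, namely the centre of the corresponding tripod of $T$. Apply Lemma \ref{lem_make_tight} and Theorem \ref{thm_tech}. We obtain an automorphism $\alpha$ and a $G$-complex $X$ of bounded size, with $\alpha(S)$ close to $S(X)$. The edges of $X$ that lie in $2$-cells are coloured, equivariantly, and the boundary of each $2$-cell is monochromatic.

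Modulo $2$, an embedded cycle of $X^{(1)}$ is a sum of boundaries of $2$-cells. So its edges of a given colour form a cycle modulo $2$, and it is monochromatic. Say that two edges are in the same \emph{lobe} if they are equal or lie on a common embedded cycle. Lobes are convex subgraphs, and the incidence graph of vertices and lobes is a $G$-tree $T_X$ with finite edge stabilizers. A lobe either is a single edge or is monochromatic. So every infinite vertex stabilizer of $T_X$ fixes a vertex of $T$. Conversely, one-ended subgroups are elliptic in $T_X$. It follows that the infinite vertex stabilizers of $T$ and $T_X$ are the same, and that $T_X$ is a Stallings--Dunwoody tree.

By Lemma \ref{lem_svarc}, $X^{(1)}$ is quasi-isometric to the Cayley graph of $(G,\alpha(S))$ with bounded constants. So $X^{(1)}$ and its lobes have bounded hyperbolicity constants. The stabilizer of a lobe acts on it with boundedly many orbits of edges, so it is a hyperbolic group of bounded size by Lemma \ref{lem_hyp}(1). Choose representatives of the vertices and edges of $T_X/G$ within bounded distance of the base vertex of $X$. This gives a bounded graph of groups. Its standard generators move the base vertex by a bounded amount. Conversely, following a path through the successive lobes that it meets expresses each element of $S(X)$ as a word of bounded length in these generators. So they are close to $\alpha(S)$, and $\alpha$ is the required bounded isomorphism.

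Finally we make the graph of groups reduced by a bounded number of collapses. Each of them absorbs a finite vertex group into an adjacent one, and preserves all these properties.
\end{proof}

\subsection{All hyperbolic groups}

We use the following fact, due to Forester and to Guirardel and Levitt \cite{Forester}, \cite[Theorem 7.2]{GL}: \emph{two reduced $G$-trees with finite edge stabilizers and with the same elliptic subgroups are related by a finite sequence of slides.}

In a graph of groups, a \emph{slide} is the following move. Let $e$ and $e'$ be distinct edges with ends at a vertex $v$, with attaching maps $i_e$ and $i_{e'}$. Let $j_{e'}$ be the attaching map at the other end $w$ of $e'$. Suppose that $g\in G_v$ conjugates the image of $i_e$ into the image of $i_{e'}$. One moves this end of $e$ to $w$, with the attaching map
$$\ad_{g'}\circ j_{e'}\circ i_{e'}\m\circ\ad_g\circ i_e,$$
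where $g'$ is any element of $G_w$. The vertex groups and the number of edges do not change.

\begin{thm}\label{thm_iso}
If two hyperbolic groups $G,G'$ of size at most $n$ are isomorphic, then there is a bounded isomorphism between them.
\end{thm}

\begin{proof}
By Proposition \ref{prop_SD}, we may replace $G$ and $G'$ by the fundamental groups of bounded reduced Stallings--Dunwoody graphs of groups $\bbG$ and $\bbG'$. Identify $G$ with $G'$ by some isomorphism. The two Bass--Serre trees are then related by slides. So there is a sequence of slides $\bbG=\bbG_0,\bbG_1,\dots,\bbG_k$ such that $\bbG_k$ and $\bbG'$ are isomorphic as graphs of groups.

All the $\bbG_i$ have the vertex groups of $\bbG$, with the same presentations. By Lemma \ref{lem_hyp}(2) we may choose their attaching maps with values in balls of one fixed bounded radius. By Lemma \ref{lem_hyp}(3), the elements $g,g'$ used in each slide may be replaced by elements of bounded length without changing the resulting attaching map. So consecutive terms have boundedly isomorphic fundamental groups. The number of possibilities for $\bbG_i$ is bounded, and after removing repetitions we may assume that $k$ is bounded. Hence there is a bounded isomorphism from $\pi_1\bbG$ to $\pi_1\bbG_k$.

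The isomorphism between $\bbG_k$ and $\bbG'$ consists of an isomorphism of graphs, isomorphisms of edge groups, and isomorphisms $\phi_v$ of vertex groups, which commute with the attaching maps up to conjugation. Apply Theorem \ref{thm_mono} to each $\phi_v$, taking the incident edge groups as the given finite subgroups. This replaces $\phi_v$ by an isomorphism of bounded length that still commutes with the attaching maps up to conjugation. Its inverse has bounded length by Proposition \ref{prop_inverse}. The conjugators may be chosen of bounded length by Lemma \ref{lem_hyp}(3). These data define a bounded isomorphism from $\pi_1\bbG_k$ to $\pi_1\bbG'$.
\end{proof}

\section{Solution to the isomorphism problem}

\subsection{The algorithm}

\begin{thm}\label{thm_algo}
There is an algorithm that takes as input two finite presentations $\langle S\mid R\rangle$ and $\langle S'\mid R'\rangle$, each with an isoperimetric constant, and decides in elementary time whether they define isomorphic groups. If they do, it outputs an isomorphism and its inverse.
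\end{thm}

\begin{proof}
Let $n$ bound the sizes of the presentations and the isoperimetric constants. Both groups are hyperbolic of bounded size. A word $w$ is trivial in one of them if and only if it is freely equal to a product of at most $n|w|$ conjugates of relators and their inverses, by elements of $|w|$-bounded length. So the word problem is solvable in $|w|$-bounded time.

Let $B$ be the bound given by Theorem \ref{thm_iso}. Enumerate all pairs consisting of a map from $S$ to words of length at most $B$ on $S'$, and a map from $S'$ to words of length at most $B$ on $S$. For each pair, use the word problem to check whether the two maps define mutually inverse morphisms. This takes bounded time. By Theorem \ref{thm_iso}, the groups are isomorphic if and only if some pair passes the test.
\end{proof}

\subsection{Other applications}\label{sec_appl}

A $C'(1/6)$ presentation is a Dehn presentation by Greendlinger's lemma, and so is a one-relator presentation whose relator is a proper power, by Newman's spelling theorem \cite[Chapters IV and V]{LS}. For these classes Theorem \ref{thm_algo} applies with $K=1$, and the input consists of the presentations alone.

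By a theorem of Bartels and L\"uck \cite{BL}, two closed aspherical manifolds of dimension at least $5$ with isomorphic hyperbolic fundamental groups are homeomorphic. Suppose that each is given by a triangulation and by an isoperimetric constant for the presentation read on its $2$-skeleton. Then Theorem \ref{thm_algo} decides in elementary time whether they are homeomorphic. This includes all closed negatively curved manifolds in these dimensions, and it completes the proof of Corollary \ref{intro_cor}.

Finally, Theorem \ref{thm_algo} allows torsion. It can therefore replace \cite{DG11} in the algorithm of \cite[Section 6]{DG18}, where it compares the finite Dehn fillings of two relatively hyperbolic groups. Once isoperimetric constants for two fillings have been found, that comparison takes elementary time.

\end{document}
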